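\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hom}{\operatorname{Homeo}_{\bZ}(\bR)}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{A surgery triangle for taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If two Dehn fillings in a surgery triad are L-spaces, then so is the third. Clay and Watson asked whether left-orderability obeys the same rule, and the L-space conjecture raises the same question for taut foliations. We prove the rule for taut foliations transverse to the core of the filling. It holds for every knot of genus $g$ once the third slope has distance more than $4g-2$ from the longitude, and for all triads when $g=1$. For a knot in $S^3$ we also show that if a single surgery with coefficient $r>4g-4$ has no taut foliation, then no coefficient larger than $r$ is the boundary slope of a taut foliation of the exterior. Cables of the figure eight knot show that both bounds are sharp up to a small additive constant. These results follow from a deformation theorem: any taut foliation of the exterior can be modified to realize an interval of boundary slopes whose two endpoints have distances from the longitude summing to at most $4g-2$. No hypothesis is made on the geometry of the knot or the dynamics of the foliation.
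\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the behaviour of taut foliations under Dehn surgery. We ask whether the foliations of related surgeries constrain one another in the way that their Heegaard Floer homology groups do. Our starting point is the usual definition.

\begin{definition}
A co-oriented codimension one foliation of a compact oriented 3-manifold, transverse to the boundary, is taut if every leaf meets a closed transversal.
\end{definition}

All foliations will be co-oriented. They are only assumed to be topological, but may always be isotoped to have smooth leaves \cite{Calegari2001}; see \cite{CKR} for a comparison of the notions of tautness.

According to the L-space conjecture \cite{BGW,Juhasz}, three conditions on an irreducible rational homology sphere are equivalent: it is not an L-space, its fundamental group is left-orderable, and it carries a taut foliation. The first condition is governed by a surgery exact triangle, which is the source of most known L-spaces. The other two have had no comparable general principle.

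To state the principle, let $M$ be a \emph{knot manifold}: a compact, connected, oriented, irreducible 3-manifold whose boundary is an incompressible torus. A slope is a line in $H_1(\partial M;\bR)$. We identify a rational slope with a primitive class $\alpha$, and write $M(\alpha)$ for the Dehn filling, $\lambda$ for the rational longitude and $\Delta$ for the distance between rational slopes. The classes $\alpha$, $\beta$, $\alpha+\beta$ form a \emph{triad} if $\Delta(\alpha,\beta)=1$, neither $\alpha$ nor $\beta$ is $\pm\lambda$, and
\[\Delta(\alpha+\beta,\lambda)=\Delta(\alpha,\lambda)+\Delta(\beta,\lambda).\]
When $b_1(M)=1$, this says that the orders of the first homology groups of the fillings add. Ozsv\'ath and Szab\'o proved that if $M(\alpha)$ and $M(\beta)$ are L-spaces, then so is $M(\alpha+\beta)$ \cite[Proposition 2.1]{OS-lens}. Clay and Watson \cite[Section 1.1]{CW} posed the corresponding problem for left-orderings and left it open. We record it together with its counterpart for foliations.

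\begin{question}\label{qst:triad}
Given a triad, suppose that neither $M(\alpha)$ nor $M(\beta)$ has left-orderable fundamental group (respectively, a taut foliation). Is the same true of $M(\alpha+\beta)$?
\end{question}

We study the second version, in the language of slope detection \cite{BC,BGH}. A foliation of a torus without Reeb annuli is a suspension, and has a well-defined slope.

\begin{definition}
A slope is detected if some taut foliation of $M$ meets $\partial M$ in a suspension of that slope. It is strongly detected if this suspension can be taken to be linear.
\end{definition}

Thus a rational slope $\alpha$ is strongly detected precisely when $M(\alpha)$ has a taut foliation transverse to the core of the filling. Our main result is a surgery triangle for such foliations.

\begin{theorem}[\bf see Corollary \ref{cor:triangle} and Theorem \ref{thm:genus-one}]\label{thm:triangle-intro}
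Let $M$ be a knot manifold whose longitude bounds an oriented surface of genus $g$. Let $\alpha,\beta,\alpha+\beta$ be a triad, and suppose that $\Delta(\alpha+\beta,\lambda)>4g-2$ or that $g=1$. If $\alpha+\beta$ is detected, then at least one of $\alpha$ and $\beta$ is strongly detected. In particular, if $M(\alpha+\beta)$ has a taut foliation transverse to the core, then so does $M(\alpha)$ or $M(\beta)$.
\end{theorem}

There is also a version for longitudes that are only rationally null-homologous. For knots in $S^3$, the best known consequence of the exact triangle is that a positive L-space surgery forces all larger surgeries to be L-spaces. We obtain the following counterpart, with slopes written as surgery coefficients.

\begin{theorem}[\bf see Theorem \ref{thm:knots}]\label{thm:knots-intro}
Let $K$ be a knot in $S^3$ of genus $g\ge1$.
\begin{enumerate}
\item If $r>4g-4$ and $S^3_r(K)$ has no taut foliation, then no slope $s\in(r,\infty)$ is detected.
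\item If some slope in $(4g-2,\infty)$ is detected, then $S^3_s(K)$ has a taut foliation for every rational $s>4g-4$.
\end{enumerate}
\end{theorem}

So one foliation of the exterior, even one that extends over no filling, produces foliations on all large surgeries. Both theorems come from a bound on the slopes at which a taut foliation can be rigid.

\begin{theorem}[\bf see Corollary \ref{cor:interval}]\label{thm:interval-intro}
With $M$ as in Theorem \ref{thm:triangle-intro}, every detected slope other than $\lambda$ lies in a closed arc of slopes, possibly a point, whose interior is strongly detected and whose endpoints $\alpha^\pm$ are rational and satisfy
\[\Delta(\alpha^-,\lambda)+\Delta(\alpha^+,\lambda)\le 4g-2.\]
\end{theorem}

A numerical hypothesis cannot be avoided. In Section \ref{sub:cables} we give knots of every genus $g\ge2$ for which Question \ref{qst:triad} has a negative answer at $\Delta(\alpha+\beta,\lambda)=4g-5$, and for which the conclusion of Theorem \ref{thm:knots-intro}(1) fails at $r=4g-6$.

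Two limitations should be noted. We do not prove the analogous theorems for left-orderings. Also, our construction starts from a foliation transverse to $\partial M$, so we do not exclude taut foliations of $M(\alpha+\beta)$ that cannot be made transverse to the core.

\subsection{Background and further motivation}
L-spaces have no taut foliations \cite{OS-genus,Bowden,KR}. Rasmussen and Rasmussen showed that the L-space slopes of a knot manifold form an interval, with endpoints determined by the Turaev torsion \cite{RR}. For a knot in $S^3$ with a positive L-space surgery, the finite slopes in this interval are those with $r\ge 2g-1$ \cite{OS-rational}. The L-space conjecture therefore predicts a rigid structure for the set of detected slopes. For graph manifolds this is established \cite{BC,BC-slopes,HRRW}. In general, Boyer, Gordon and Hu point out that even the relation between detection and Dehn filling is conjectural \cite[Section 1]{BGH}.

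Most other work on foliations and surgery constructs them for particular slopes or knots. Roberts treats fibred knots \cite{Roberts}, Li and Roberts find an interval about $0$ for every non-trivial knot in $S^3$ \cite{LR}, and Nie treats positive braid closures \cite{Nie}. For left-orderings, the criterion of \cite{CW} has recently been developed further by Clay, Lu and Staruch \cite{CLS}.

The closest general results that we know are those of Lyu, who uses branched surfaces to perturb irrational boundary slopes \cite{Lyu}, and of Massoni and Zung \cite{MZ}. Using contact geometry, Massoni and Zung prove convexity, rationality and filling theorems for the slopes of foliations transverse to a fixed flow. In particular, on a knot manifold these slopes form an interval, and its interior rational slopes are strongly detected. What Theorem \ref{thm:interval-intro} adds is a bound on the endpoints that depends only on the genus. The bound is on a \emph{sum} of two distances, and this is what produces the triangle.

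Our method is elementary. A Seifert surface can be placed so that it has exactly $2g-1$ tangencies with the foliation, all saddles. If the boundary slope is not $\lambda$, the induced foliation of the surface flows inwards along the whole boundary, and all but at most $4g-2$ of the entering leaves wander forever. We cut along the surface and reglue with a shear along these leaves. The exceptional leaves act as barriers, but with several parallel copies of the surface each becomes a barrier in one direction only. Changing boundary holonomy by cutting along transverse surfaces goes back to Gabai \cite{Gabai1983,Gabai1992} and Roberts \cite{Roberts}. Computing an extremal rotation number from a map of a finite set is an idea of Calegari and Walker \cite{CaW}.

\subsection{Organization}
Section \ref{sec:criterion} states the deformation theorem, derives its corollaries, and reduces it to a statement about boundary holonomy. That statement is proved by the regluing construction of Section \ref{sec:regluing}. Section \ref{sec:examples} gives applications to knots and links, and the examples showing that our bounds are nearly sharp.

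\section{A criterion for deforming boundary slopes}\label{sec:criterion}

Let $M$ be a compact, connected, oriented 3-manifold whose boundary consists of tori $T_1,\dots,T_n$. A multislope is detected (or strongly detected) if a single taut foliation realizes it on all of the $T_i$ by suspensions (or by linear foliations).

\begin{definition}
A spanning surface is a properly embedded, oriented, incompressible surface $S\subset M$, with no closed or disc components, that meets each $T_i$ in $d_i\ge1$ essential curves, all representing the same class $\lambda_i$.
\end{definition}

Complete $\lambda_i$ to a basis $\{\mu_i,\lambda_i\}$ of $H_1(T_i)$, with $\mu_i$ crossing $S$ in the direction of its co-orientation. We record the slope of $\mu_i+\rho\lambda_i$ by the real number $\rho$, so that $\lambda_i$ itself corresponds to $\pm\infty$. Write $\den\rho$ for the denominator of $\rho\in\bQ$ in lowest terms, and set $\den(\pm\infty)=0$. Then $\den\rho$ is the distance from the slope to $\lambda_i$.

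If a foliation $\cF$ meets $T_i$ in a suspension of slope other than $\lambda_i$, then $\lambda_i$ is represented by a closed transversal, which crosses $\cF$ with a well-defined sign. We call $S$ \emph{positive} for $\cF$ if this holds, with positive sign, for every $i$.

\begin{theorem}\label{thm:main}
Let $\cF$ be a taut foliation detecting $(\rho_1,\dots,\rho_n)\in\bR^n$, and let $S$ be a spanning surface that is positive for $\cF$. There are integers $k^\pm\ge0$ with $k^++k^-=-\chi(S)$, and $\rho_i^\pm\in\bQ\cup\{\pm\infty\}$ with $\rho_i^-\le\rho_i\le\rho_i^+$, such that:
\begin{enumerate}
\item $\den\rho_i^\pm\le 2k^\pm$ and $\den\rho_i^-+\den\rho_i^+\le -2\chi(S)/d_i$ for each $i$;
\item every point of $\bR^n\cap\prod_i[\rho_i^-,\rho_i^+]$ is detected;
\item every point of $\prod_i(\rho_i^-,\rho_i^+)$ is strongly detected.
\end{enumerate}
\end{theorem}

We draw some consequences before giving the proof. In the next three corollaries, $M$ is a knot manifold and $S$ is a spanning surface with $d$ boundary components. We set
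\[N=-2\chi(S)/d.\]
If $\lambda$ bounds a surface of genus $g$, then taking $S$ of minimal genus gives $d=1$ and $N\le4g-2$.

\begin{corollary}\label{cor:interval}
Every detected slope $\rho\in\bR$ lies in an interval $[\rho^-,\rho^+]$ with $\rho^\pm\in\bQ\cup\{\pm\infty\}$ and $\den\rho^-+\den\rho^+\le N$, whose real points are detected and whose interior points are strongly detected.
\end{corollary}
\begin{proof}
Choose a foliation detecting $\rho$, co-orient it so that $S$ is positive, and apply Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:triangle}
Let $\alpha,\beta,\alpha+\beta$ be a triad with $\Delta(\alpha+\beta,\lambda)>N$, and let $A$ be the open arc of slopes from $\alpha$ to $\beta$ that contains $\alpha+\beta$. If some slope in $A$ is detected, then every slope in $A$ is strongly detected, and so is at least one of $\alpha$ and $\beta$.
\end{corollary}
\begin{proof}
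After changing both signs and interchanging $\alpha$ and $\beta$ if necessary, we have $\alpha=p_0\mu+q_0\lambda$ and $\beta=p_1\mu+q_1\lambda$ with $p_0,p_1>0$ and $A=(\frac{q_0}{p_0},\frac{q_1}{p_1})$. Since $\Delta(\alpha,\beta)=1$, every fraction in $A$ has denominator at least $p_0+p_1>N$.

Apply Corollary \ref{cor:interval} to a detected slope in $A$. Neither $\rho^-$ nor $\rho^+$ can lie in $A$, so $[\rho^-,\rho^+]$ contains $[\frac{q_0}{p_0},\frac{q_1}{p_1}]$. These two intervals are not equal, because $\den\rho^-+\den\rho^+<p_0+p_1$. Hence $(\rho^-,\rho^+)$ contains $A$ and at least one of its endpoints.
\end{proof}

\begin{corollary}\label{cor:structure}
The set of detected slopes is closed. Away from $\lambda$ it is a locally finite union of closed intervals, possibly points, whose endpoints have distance at most $N$ from $\lambda$. A detected slope that is irrational, or has distance more than $N$ from $\lambda$, is strongly detected and is an interior point of this set.
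\end{corollary}
\begin{proof}
The fractions with denominator at most $N$ form a closed discrete subset of $\bR$. Everything therefore follows from Corollary \ref{cor:interval}, together with Gabai's theorem that $\lambda$ is detected \cite[Theorem 5.5]{Gabai1983}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
Let $\Hom$ be the group of increasing homeomorphisms of $\bR$ that commute with $x\mapsto x+1$. The translation number $\rot\colon\Hom\to\bR$ is continuous in the uniform topology.

A suspension on $T_i$ of slope other than $\lambda_i$ has a first return map to a closed transversal in the class $\lambda_i$. The choice of $\mu_i$ determines a lift $f\in\Hom$ of this map, up to conjugacy, which we call the \emph{return map}. The slope of the suspension is $\rot f$, and the suspension is linear when $f$ is conjugate to a translation.

Given $R\in\Hom$ and disjoint $\bZ$-periodic sets $E^+,E^-\subset\bR$, finite modulo $\bZ$, define
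\[\cU(R,E^+,E^-)=\{f\in\Hom : f<R \text{ on } E^+,\ f>R\text{ on }E^-\}.\]
This set is open and convex. Write $|E^\pm|$ for the cardinality of $E^\pm/\bZ$. The geometric part of the proof is the following statement, which is established in Section \ref{sec:regluing}.

\begin{proposition}\label{prp:realize}
Under the hypotheses of Theorem \ref{thm:main}, there are integers $k^\pm\ge0$ with $k^++k^-=-\chi(S)$, and sets $\cU_i=\cU(R_i,E_i^+,E_i^-)$, such that:
\begin{enumerate}
\item $|E_i^\pm|\le2k^\pm$ and $|E_i^+|+|E_i^-|\le-2\chi(S)/d_i$;
\item $\cU_i$ contains a return map of $\cF$ on $T_i$;
\item for any $f_1\in\cU_1,\dots,f_n\in\cU_n$, some taut foliation of $M$ has return map $f_i$ on $T_i$ for each $i$.
\end{enumerate}
\end{proposition}

It remains to find the translation numbers that occur in such a set.

\begin{lemma}\label{lem:rotation}
If $\cU=\cU(R,E^+,E^-)$ is non-empty, then $\rot(\cU)=\bR\cap[\rho^-,\rho^+]$, where $\rho^\pm\in\bQ\cup\{\pm\infty\}$ and $\den\rho^\pm\le|E^\pm|$.
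\end{lemma}
\begin{proof}
The set $\rot(\cU)$ is an interval, since $\cU$ is convex. We treat its upper end; the lower end is symmetric. Fix $f_0\in\cU$. If $E^+$ is empty, then $f_0+c\in\cU$ for all $c>0$, and $\rho^+=+\infty$.

Otherwise, define $P\colon E^+\to E^+$ by
\[P(x)=\min\{x'\in E^+ : x'\ge R(x)\}.\]
This induces a self-map of the finite set $E^+/\bZ$, so there is an $x_0\in E^+$ with $P^p(x_0)=x_0+q$, for some integers $q$ and $1\le p\le|E^+|$. Each $f\in\cU$ is increasing and satisfies $f<P$ on $E^+$. Hence $f^p(x_0)<x_0+q$, and $\rot f\le q/p$.

To see that this value is attained, write $x_*$ for the predecessor of $x$ in $E^+$. By the definition of $P$ we have $P(x)_*<R(x)$. Choose $\delta>0$ so small that, for all $x\in E^+$,
\[x_*+\delta<x,\qquad R(x_*)+\delta<R(x),\qquad P(x)_*+3\delta<R(x).\]
There is then an $f_1\in\Hom$ with $f_1(x_*+\delta)=R(x)-2\delta$ and $f_1(x)=R(x)-\delta$ for all $x\in E^+$. The map $f=\max(f_0,f_1)$ lies in $\cU$ and satisfies $f(x_*+\delta)\ge P(x)_*+\delta$. Iterating from $y=(x_0)_*+\delta$ gives $f^p(y)\ge y+q$. Thus $\rot f=q/p$.
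\end{proof}

\begin{lemma}\label{lem:linear}
In Lemma \ref{lem:rotation}, for every $\rho\in(\rho^-,\rho^+)$ the set $\cU$ contains a conjugate of the translation $\tau_\rho(x)=x+\rho$.
\end{lemma}
\begin{proof}
For $\psi\in\Hom$, the map $\psi^{-1}\tau_\rho\psi$ lies in $\cU$ if and only if
\[\psi(x)+\rho<\psi(R(x))\ \text{ on }E^+,\qquad \psi(x)+\rho>\psi(R(x))\ \text{ on }E^-.\]
These conditions are convex in the pair $(\psi,\rho)$. So the values of $\rho$ for which they can be met form an interval.

The smooth diffeomorphisms in $\cU$ form a dense convex subset, so their translation numbers cover $(\rho^-,\rho^+)$. By Denjoy's theorem \cite{Denjoy}, such a diffeomorphism is conjugate to a translation when its translation number is irrational. Our interval therefore contains every irrational number in $(\rho^-,\rho^+)$, and hence all of $(\rho^-,\rho^+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
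Take the sets $\cU_i$ of Proposition \ref{prp:realize}, and define $\rho_i^\pm$ by Lemma \ref{lem:rotation}. Parts (1) and (2) of the proposition give the bounds on denominators and the inequalities $\rho_i^-\le\rho_i\le\rho_i^+$. Part (3) gives detection, by Lemma \ref{lem:rotation}, and strong detection, by Lemma \ref{lem:linear}.
\end{proof}

\subsection{A remark on the Euler class}
The integers $k^\pm$ will count the positive and negative saddles of $S$. By Thurston's index formula \cite{Thurston}, $k^+-k^-$ is, up to sign, the relative Euler class of $\cF$ evaluated on $S$. If this evaluation takes an extreme value $\pm\chi(S)$, then one of $k^\pm$ vanishes. In that case the interval of Theorem \ref{thm:main} extends all the way to the longitude.

\section{Regluing along a spanning surface}\label{sec:regluing}

Throughout this section, $\cF$ and $S$ are as in Theorem \ref{thm:main}. Isotope $S$ so that $\partial S$ is positively transverse to $\cF$.

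\subsection{Conventions for surfaces in general position}
We say that $S$ is in \emph{general position} if it is transverse to $\cF$ except at finitely many interior points, called saddles. Near each saddle we require coordinates in which the leaves are the planes $z=\text{constant}$ and $S$ is the graph $z=xy$. We use the following theorem of Roussarie \cite{Roussarie} and Thurston \cite{Thurston}. See \cite[Section 2]{GY} for the form stated here, which allows boundary, disconnected surfaces, and foliations that are only leafwise smooth.

\begin{theorem}[\bf Roussarie--Thurston]\label{thm:RT}
Let $\cF$ be a taut foliation of a compact oriented 3-manifold, and let $S$ be a properly embedded, oriented, incompressible surface with no closed components and with boundary transverse to $\cF$. Then $S$ is isotopic to a surface in general position with boundary transverse to $\cF$.
\end{theorem}

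Assume from now on that $S$ is in general position. The leaves of $\cF$ cut out a singular foliation $\cG$ of $S$, which is oriented by the co-orientations of $S$ and $\cF$. All components of $\partial S$ cross $\cF$ with the same sign. We may therefore take $\cG$ to point inwards along the whole of $\partial S$. By the Poincar\'e--Hopf theorem, there are exactly $-\chi(S)$ saddles.

\begin{definition}
A point of $\partial S$ is special if the leaf of $\cG$ that starts there runs into a saddle.
\end{definition}

Each saddle has two incoming separatrices, and so accounts for at most two special points.

\subsection{Shearing along wandering leaves}
Let $J\subset\partial S$ be a compact interval containing no special point. Let $U\subset S$ be the union of the leaves of $\cG$ that start in $J$. These leaves are pairwise disjoint infinite rays, since they can neither return to $\partial S$ nor end at a saddle.

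\begin{lemma}\label{lem:shear}
Any homeomorphism $\kappa$ of $\partial S$ supported in $J$ extends to a homeomorphism $H$ of $S$ that preserves $\cG$ and is the identity outside $U$. Moreover, $H$ is isotopic to the identity through homeomorphisms that are the identity outside $U$.
\end{lemma}
\begin{proof}
Choose a fine triangulation of $S$, with the saddles among its vertices, whose edges are transverse to $\cG$. We may identify each triangle with an affine one, so that $\cG$ is given on it by the level sets of an affine function that is non-constant on each edge.

Every ray of $U$ crosses edges infinitely often. As the starting point moves along $J$, the sequence of edges crossed changes only when the ray passes over a vertex. Such a vertex is a regular point of $\cG$, so only finitely many terms of the sequence are affected. There are finitely many vertices, and each lies on at most one ray, which passes through it once. Consequently, after a compact initial portion, all rays of $U$ cross the same sequence of edges. That is,
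\[U=Q_0\cup Q_1\cup Q_2\cup\cdots,\]
where $Q_0$ is a foliated rectangle with $J$ as one side, and each $Q_m$ with $m\ge1$ is a quadrilateral lying between two level sets in a triangle and containing no vertex. Consecutive pieces share a transverse side, and the pieces are otherwise disjoint. Those lying in a given triangle occupy disjoint intervals of levels. Hence the lengths of these intervals tend to $0$ as $m\to\infty$.

Identify $Q_m$ with $[0,1]\times J$. The second coordinate is the starting point of the ray, and for $m\ge1$ the first is the affine parameter along the level segment. Define $H(u,y)=(u,\kappa(y))$ on each $Q_m$, and let $H$ be the identity outside $U$. The definitions agree on shared sides, and $H$ fixes the two extreme rays of $U$ pointwise. The distance by which $H$ moves points of $Q_m$ tends uniformly to $0$ as $m\to\infty$.

The union of the rays starting in the interior of $J$ is open in $S$, and $H$ is continuous there. Any other point $z$ is fixed by $H$. If a sequence tending to $z$ lies outside $U$, or in finitely many $Q_m$, then its image clearly tends to $z$. If it lies in pieces $Q_m$ with $m\to\infty$, the same follows from the estimate above. So $H$ is continuous, and its inverse is obtained from $\kappa^{-1}$.

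Finally, apply the construction to an isotopy from $\kappa$ to the identity supported in $J$. The estimate is uniform in the parameter, so this gives the required isotopy.
\end{proof}

Now let $H$ be a composition of finitely many homeomorphisms given by Lemma \ref{lem:shear}, with corresponding sets $U_1,\dots,U_\ell$. Cut $M$ along $S$ and reglue by $H$. The isotopy from $H$ to the identity identifies the result with $M$, by a homeomorphism that is the identity outside a small neighbourhood of $S$.

\begin{lemma}\label{lem:reglue}
The pieces of $\cF$ fit together to give a taut foliation $\cF'$ of the reglued manifold. On $\partial M$, it is obtained from $\cF$ by inserting $H|_{\partial S}$ into the holonomy across $\partial S$.
\end{lemma}
\begin{proof}
Near a point of $S$ that is not a saddle, the foliation on each side of $S$ is the product of $\cG$ with an interval. Since $H$ preserves $\cG$, the reglued pieces again form a foliation there.

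Near a saddle use the coordinates above, and let $B^\pm=\{\pm(z-xy)\ge0\}$ be the two sides of $S$. No separatrix lies in any $U_j$, so $H$ fixes the $x$- and $y$-axes pointwise near the origin. Hence its germ factors as $H_1H_2$, with $H_1$ supported in $\{xy\ge0\}$ and $H_2$ in $\{xy\le0\}$.

Over the first quadrant, horizontal translation in the direction $(1,1,0)$ identifies the region $\{0\le z\le xy\}$ with the product of that quadrant of $S$ and a half-line. Under this identification $\cF$ is the product of $\cG$ and the half-line. The map $H_1\times\id$ thus preserves $\cF$, and it is the identity where $z=0$. Do the same over the third quadrant, and extend by the identity where $z\le0$. This extends $H_1$ to a foliation-preserving germ of $B^-$. In the same way $H_2$ extends over $B^+$. These two extensions identify the reglued neighbourhood with the original one, so $\cF'$ is a foliation near the saddle too.

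The co-orientations match, and the description on $\partial M$ is immediate. It remains to prove tautness. A co-oriented foliation that is not taut has a \emph{dead end}: a compact region $W$ whose frontier is a non-empty finite union of compact leaves, all co-oriented into $W$ \cite{Novikov,Goodman}. Suppose that $\cF'$ has one.

A compact leaf meets a compact transversal in finitely many points, whereas each ray in $U_j$ crosses some edge of the triangulation infinitely often. So the frontier of $W$ misses every $U_j$. As $U_j$ is connected, it lies either inside or outside $W$. It follows that $H$ preserves $W\cap S$ and fixes the points where the frontier of $W$ meets $S$. Cutting $W$ along $S$ and regluing by the identity therefore gives a dead end for $\cF$. No closed transversal can meet its frontier, which contradicts the tautness of $\cF$.
\end{proof}

\subsection{Parallel copies of the surface}
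Shearing along one copy of $S$ cannot move the special points. With several copies, each can be passed in one direction.

\begin{lemma}\label{lem:collar}
There is a family $S_t$, $t\in[0,1]$, of disjoint parallel copies of $S$, with $t$ increasing in the direction of the co-orientation of $S$, such that:
\begin{enumerate}
\item each $S_t$ is in general position, with boundary positively transverse to $\cF$;
\item the saddles of the $S_t$ trace out $-\chi(S)$ arcs transverse to $\cF$;
\item the special points of the $S_t$ trace out disjoint arcs in $\partial M$, defined for all $t\in[0,1]$, and each of these crosses $\cF$ with the same sign as the arc of saddles to which it leads.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a thin collar of $S$ whose collar lines lie in leaves away from the saddles, and whose levels near each saddle are the graphs $z=xy\pm\epsilon t$. This gives (1) and (2).

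Let $t_0\in(0,1)$ be a parameter at which the number of special points is greatest; this number is at most $-2\chi(S)$. A separatrix from $\partial S_{t_0}$ to a saddle is a compact arc, along which $S_{t_0}$ is transverse to $\cF$ except at the saddle. It therefore persists for nearby $t$, and varies continuously. By maximality, no other special points appear for $t$ near $t_0$. Restrict to a small interval about $t_0$ and rescale.

Each special point $x(t)$ is now joined to its saddle by a continuously varying path in a leaf of $\cF$. Holonomy along this path shows that $x(t)$ crosses the leaves monotonically, in the same direction as the saddle does.
\end{proof}

Let $k^+$ and $k^-$ be the numbers of arcs of saddles that cross $\cF$ positively and negatively. Fix a boundary torus $T=T_i$. Among the $d_i$ components of $\partial S_t\cap T$, let $C_t$ be one with the fewest special points, chosen continuously in $t$. Parametrize $C_t$ by $\bR/\bZ$ in the positive direction, continuously in $t$, so that its special points form a constant set. Lift this set to $E=E^+\sqcup E^-\subset\bR$, where $E^\pm$ corresponds to the saddles of sign $\pm$. Then
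\begin{equation}\label{eq:count}
|E^\pm|\le2k^\pm,\qquad |E^+|+|E^-|\le-2\chi(S)/d_i.
\end{equation}

The foliation on $T$ has no closed leaf parallel to $C_t$. So its leaves cross each of the annuli into which the curves $C_t$ divide $T$. For $s\le t$, let $\theta_{s,t}\in\Hom$ be the holonomy from $C_s$ to $C_t$, lifted continuously so that $\theta_{s,s}=\id$. Let $R$ be the holonomy from $C_1$ to $C_0$ through the rest of $T$, lifted so that $R\theta_{0,1}$ is the return map. Set
\[\cH=\{h\in\Hom : h(x)<x\text{ on }E^+,\ h(x)>x\text{ on }E^-\}.\]
If $x\in E^+$ and $s<t$, then by Lemma \ref{lem:collar}(3) the point $x$ of $C_t$ lies on the positive side of the leaf through the point $x$ of $C_s$. This says that $\theta_{s,t}(x)<x$. The opposite inequality holds on $E^-$, and so
\begin{equation}\label{eq:theta}
\theta_{s,t}\in\cH\quad\text{for all }s<t.
\end{equation}

Let $\cK\subset\Hom$ be the subgroup generated by the maps that are supported, modulo $\bZ$, in a compact interval of length less than $1$ disjoint from $E$. If $E$ is non-empty, $\cK$ consists of the maps that equal the identity near $E$. If $E$ is empty, $\cK$ is all of $\Hom$. By Lemma \ref{lem:reglue}, any element of $\cK$ can be inserted into the holonomy across any $C_t$.

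\begin{lemma}\label{lem:factor}
Let $h\in\cH$. For every sufficiently large integer $k$, there are $\kappa_0,\dots,\kappa_k\in\cK$ such that
\[h=\kappa_k\,\theta_k\,\kappa_{k-1}\cdots\kappa_1\,\theta_1\,\kappa_0,\qquad\text{where }\theta_j=\theta_{(j-1)/k,\,j/k}.\]
\end{lemma}
\begin{proof}
This is clear if $E$ is empty. Otherwise let $2\epsilon$ be the least distance between points of $E$. Call an element of $\cH$ \emph{small} if it moves each point of $E$ by less than $\epsilon$.

We first show that $g\in\cK\theta\cK$ whenever $g$ and $\theta$ are small. For each $x\in E$, the points $g(x)$ and $\theta(x)$ both lie in $(x-\epsilon,x)$ or both lie in $(x,x+\epsilon)$. These intervals are disjoint from $E$ and from one another. So some $\kappa\in\cK$ agrees with $g\theta^{-1}$ near $\theta(E)$. Then $(\kappa\theta)^{-1}g$ is the identity near $E$, and hence lies in $\cK$.

By \eqref{eq:theta} and continuity, every $\theta_j$ is small when $k$ is large. It is therefore enough to write $h$ as a product of $k$ small elements. Put $h_s=(1-s)\id+sh$ and $g_j=h_{j/k}\,h_{(j-1)/k}^{-1}$, so that $h=g_k\cdots g_1$. Given $x$, let $s=(j-1)/k$ and $y=h_s^{-1}(x)$. Then
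\[g_j(x)-x=\frac{h(y)-y}{k},\]
which is uniformly less than $\epsilon$ in absolute value when $k$ is large.

To check its sign, suppose that $x\in E^+$. If $s=0$, then $y=x$ and $h(y)<y$. If $s>0$, then $h_s(x)<x=h_s(y)$, so $x<y$ and $s(h(y)-y)=x-y<0$. In both cases $g_j(x)<x$. The argument for $E^-$ is symmetric, so $g_j$ is a small element of $\cH$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:realize}]
Make the choices above on each torus $T_i$, obtaining $R_i$, $E_i^\pm$ and $\cH_i$. Note that $\cU_i=R_i\cH_i$. Part (1) is \eqref{eq:count}, and part (2) follows from \eqref{eq:theta}.

For part (3), write $f_i=R_ih_i$ with $h_i\in\cH_i$. Apply Lemma \ref{lem:factor} to every $h_i$, with a common value of $k$, to obtain maps $\kappa_{i,j}$. For $j=0,\dots,k$ in turn, use Lemmas \ref{lem:shear} and \ref{lem:reglue} to reglue along $S_{j/k}$, inserting $\kappa_{i,j}$ on the chosen curve in $T_i$ and the identity on the other boundary curves. Each step preserves tautness. Each is supported near its own surface, so the remaining surfaces and their singular foliations are unaffected. The final foliation has return map $R_ih_i=f_i$ on $T_i$.
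\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Surgery on knots in the 3-sphere}
For a knot in $S^3$, the surgery coefficient $r$ corresponds to $\rho=1/r$ in the coordinate of Section \ref{sec:criterion}. The meridian $\rho=0$ is not strongly detected, because $S^3$ has no taut foliation \cite{Novikov}. We will use repeatedly that a positive fraction $\rho$ satisfies $\den\rho\ge1/\rho$.

\begin{theorem}\label{thm:knots}
Let $K$ be a knot in $S^3$ of genus $g\ge1$, and let $r,r',s$ denote real surgery coefficients.
\begin{enumerate}
\item If some $r>4g-4$ is not strongly detected, then no $s>r$ is detected.
\item If some $s>4g-2$ is detected, then every $r>4g-4$ is strongly detected.
\item If $2g-1\le r<r'$ and neither $r$ nor $r'$ is strongly detected, then no $s\in(r,r')$ is detected.
\end{enumerate}
\end{theorem}

In particular, by (3), the coefficients in $[2g-1,\infty)$ that are not strongly detected form an interval.

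\begin{proof}
In each case suppose that $s$ is detected. Apply Theorem \ref{thm:main} to a minimal genus Seifert surface to obtain an interval $[\rho^-,\rho^+]$ containing $1/s$. Here $k^++k^-=2g-1$. If $\rho^-$ is finite, then $k^-\ge1$, and so
\begin{equation}\label{eq:plus}
\den\rho^+\le2k^+\le4g-4.
\end{equation}

(1) Neither $0$ nor $1/r$ is interior to $[\rho^-,\rho^+]$, so $0\le\rho^-\le1/s\le\rho^+\le1/r$. Then $\den\rho^+\ge r>4g-4$, contradicting \eqref{eq:plus}.

(2) Neither endpoint lies in $(0,\frac1{4g-2})$, and this interval contains $1/s$. Hence $\rho^-\le0<\rho^+$. Since $0$ is not interior, $\rho^-=0$. By \eqref{eq:plus}, either $\rho^+=+\infty$ or $1/\rho^+\le4g-4$. Thus $1/r\in(\rho^-,\rho^+)$ for every $r>4g-4$.

(3) As in (1), we have $1/r'\le\rho^-\le1/s\le\rho^+\le1/r$. Then
\[\den\rho^-+\den\rho^+\ge s+r>4g-2,\]
a contradiction.
\end{proof}

\subsection{Surgery on genus one knots}
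In genus one there is a single saddle, and no numerical hypothesis is needed.

\begin{theorem}\label{thm:genus-one}
Let $M$ be a knot manifold whose longitude bounds an oriented surface of genus one. Then the set of detected slopes is connected. If $\alpha,\beta,\alpha+\beta$ is any triad and $\alpha+\beta$ is detected, then $\alpha$ or $\beta$ is strongly detected.
\end{theorem}
\begin{proof}
The surface is incompressible, since $\partial M$ is. We have $k^++k^-=1$ in Theorem \ref{thm:main}, so one of $\rho^\pm$ is infinite. Every detected $\rho\in\bR$ is therefore the endpoint of an open ray of strongly detected slopes, which joins it to $\lambda$. As $\lambda$ is detected, this proves connectedness. For a triad, $\alpha+\beta$ lies strictly between $\alpha$ and $\beta$ in the coordinate $\rho$, so its ray contains one of them.
\end{proof}

\subsection{Large surgery on links}
Large surgeries on a link also behave uniformly.

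\begin{theorem}
Let $L$ be a non-split link in $S^3$ with $n\ge2$ components. There is a constant $r_0$ with the following property. If one multislope with surgery coefficients in $(r_0,\infty)^n$ is detected, then all such multislopes are strongly detected, and every surgery on $L$ with all coefficients greater than $r_0$ has a taut foliation.
\end{theorem}
\begin{proof}
For each orientation $o$ of $L$, choose a Seifert surface $S_o$ without closed components and of maximal Euler characteristic. It is incompressible, and has no disc component since $L$ is non-split. Let $b_i(o)\in\bZ$ be its boundary slope on the $i$-th component, and let $r_0$ be the largest of the numbers $b_i(o)-2\chi(S_o)$.

Suppose that $\cF$ detects $(r_1,\dots,r_n)\in(r_0,\infty)^n$. Since $r_i>b_i(o)$ for every $o$, the sign with which $\partial S_o$ crosses $\cF$ on $T_i$ depends only on the orientation of the $i$-th component, and changes with it. We may therefore choose $o$ so that $S_o$ is positive for $\cF$.

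A coefficient $r>r_0$ on $T_i$ corresponds to $\rho=\pm1/(r-b_i(o))$, with a sign independent of $r$. These values form an open interval containing no fraction of denominator at most $-2\chi(S_o)$. That interval contains $\rho_i$ and neither of $\rho_i^\pm$, so it lies in $(\rho_i^-,\rho_i^+)$. Now apply Theorem \ref{thm:main}(3).
\end{proof}

\subsection{Surgery on cables of the figure eight knot}\label{sub:cables}
Finally, we show that the bounds cannot be improved by much. For odd $q\ge1$, let $K_q$ be the two-strand $(2,q)$-cable of the figure eight knot $K_0$. Its genus is $g=(q+3)/2$, so $2q=4g-6$.

\begin{proposition}
Every rational surgery coefficient $r\ne2q$ is strongly detected for $K_q$, but $S^3_{2q}(K_q)$ has no taut foliation.
\end{proposition}
\begin{proof}
The exterior of $K_q$ is the union of the exterior of $K_0$ and a cable space, whose Seifert fibres have slope $2q$ on the outer boundary. For rational $r\ne2q$, the cable space fibres over the circle by horizontal surfaces with boundary slope $r$ on the outer torus and $r/4$ on the inner torus. By Roberts \cite{Roberts}, every rational surgery coefficient is strongly detected for $K_0$. Glue a foliation of slope $r/4$ to this fibration. Each leaf of the result contains a leaf of the former foliation, so the result is taut.

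On the other hand, $S^3_{2q}(K_q)\cong\bR P^3\,\#\,S^3_{q/2}(K_0)$ \cite{Gordon}. This manifold is reducible and is not $S^1\times S^2$, so it has no taut foliation \cite{Novikov}.
\end{proof}

The coefficients $\infty$, $2q$, $2q+1$ form a triad. The first two fillings have no taut foliation, while the third slope is strongly detected and has distance $4g-5$ from the longitude. Hence the bound $4g-2$ in Theorem \ref{thm:triangle-intro} cannot be lowered to $4g-6$. Likewise, the conclusion of Theorem \ref{thm:knots-intro}(1) fails at $r=4g-6$. In particular, the threshold there cannot be replaced by the value $2g-1$ familiar from Heegaard Floer homology.

The same triad shows that the version of Question \ref{qst:triad} for left-orderings also needs a hypothesis. Take $q=1$. The group of $S^3$ is trivial, and so is not left-orderable in the convention of \cite{CW}. The group of $S^3_2(K_1)$ has torsion. However, $S^3_3(K_1)\cong S^3_{3/4}(K_0)$ \cite{Gordon} has left-orderable fundamental group \cite{BGW}. These examples rely on a reducible filling, and are consistent with the L-space conjecture.

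\end{document}
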